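# The dual topology of compact extensions of nilpotent Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G=K\ltimes N$, where $K$ is a compact Lie group and $N$ is a simply connected nilpotent Lie group. We prove that the Kirillov–Lipsman map from $\widehat G$ to the space of coadjoint orbits is always continuous. It need not be a homeomorphism, even when it is bijective. We show that the failure is measured by one saturation factor: for some integer $m=m(G)$, quantizing $m\mathcal O$ in place of $\mathcal O$ embeds the whole admissible orbit space homeomorphically in $\widehat G$. As a consequence we prove the Benson–Ratcliff conjecture for all nilpotent Gelfand pairs.

## 1. Introduction

Throughout, $G=K\ltimes N$. Here $K$ is a compact Lie group, possibly disconnected, and $N$ is a connected, simply connected nilpotent Lie group. The unitary dual $\widehat G$ carries the Fell topology.

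The orbit method of Pukanszky [Pu] and Lipsman [Li] attaches a coadjoint orbit $\mathcal O_\pi\subset\mathfrak g^*$ to each $\pi\in\widehat G$. These orbits are called *admissible*, and their union is denoted $\mathfrak g^\ddagger$. The *orbit map* $\widehat G\to\mathfrak g^\ddagger/G$ is finite-to-one and often bijective. The basic question is whether the topology of $\widehat G$ can be read off from the orbits.

**Previous results.**

* For trivial $K$ the orbit map is a homeomorphism. This is Brown's theorem [Br], reproved by Joy [J] and extended to exponential groups by Leptin and Ludwig [LL].
* For abelian $N$, Baggett [Ba] described the topology in Mackey's parameters. Homeomorphism theorems were obtained for $SO(n)\ltimes\mathbb R^n$ [EL], for a class of Cartan motion groups [BHR], and for $K\ltimes\mathbb R^n$ under additional hypotheses [Ra].
* Elloumi, Günther and Ludwig [EGL] proved that the orbit map is a homeomorphism for $U(n)\ltimes\mathbb H_n$.
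* Suppose that $(K,N)$ is a nilpotent Gelfand pair, that is, $L^1(N)^K$ is commutative. Its space $\Delta(K,N)$ of bounded spherical functions is the set of $\pi\in\widehat G$ with a $K$-fixed vector. Benson and Ratcliff [BR1] showed that $\pi\mapsto\mathcal O_\pi\cap\mathfrak k^\perp$ is an injection $\Delta(K,N)\to\mathfrak n^*/K$, and conjectured that it is a topological embedding. This is known for free two-step groups, for Heisenberg groups, for the class treated in [F+], and, through Vinberg's classification, for irreducible pairs; see [BR1, BR2].

To my knowledge, no result in either direction was known for general $K\ltimes N$.

**New results.** The first two theorems need no hypothesis on $K$, $N$ or the action.

**Theorem A.** *The orbit map $\widehat G\to\mathfrak g^*/G$ is continuous.*

Let $m$ be divisible by an integer $m_0=m_0(G)$ that accounts for component groups. In §2 we define, for each admissible $\mathcal O$, a canonical $\pi_m(\mathcal O)\in\widehat G$ with orbit $m\mathcal O$. If the orbit map is injective, this is simply the representation with orbit $m\mathcal O$.

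**Theorem B.** *There is a positive integer $m(G)$ such that, for every positive multiple $m$ of $m(G)$, the map*
$$\mathfrak g^\ddagger/G\to\widehat G,\qquad \mathcal O\mapsto\pi_m(\mathcal O),$$
*is a homeomorphism onto its image. That is, $\mathcal O_k\to\mathcal O$ if and only if $\pi_m(\mathcal O_k)\to\pi_m(\mathcal O)$.*

**Theorem C.** *The Benson–Ratcliff conjecture holds for every nilpotent Gelfand pair.*

The factor in Theorem B cannot be omitted, or bounded independently of $G$.

**Example.** Let $G=SU(n)\ltimes\mathfrak{su}(n)$ with $n\ge2$, the second factor being a vector group. Stabilizers in $SU(n)$ are connected, so the orbit map is bijective. Let $v\in\mathfrak{su}(n)^*$ be regular, with stabilizer $T$, and put
$$\rho_t=\operatorname{Ind}_{T\ltimes\mathfrak{su}(n)}^G(1\otimes e^{itv}),\qquad t>0.$$
Its orbit is $K\cdot(\mathfrak t^\perp\times\{tv\})$. Every traceless Hermitian matrix is unitarily conjugate to one with zero diagonal. Hence, as $t\to0$, these orbits converge to the orbit of the standard representation $\mathbb C^n$. The centre of $SU(n)$ acts trivially in $\rho_{mt}$, so $\rho_{mt}\to\operatorname{Sym}^m\mathbb C^n$ forces $n\mid m$.

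Outside the image of $\pi_m$ we obtain, in general, only the necessary condition of Theorem A. An exact criterion there would contain the branching law of every pair of compact Lie groups, already for abelian $N$. In the multiplicity-free case §5 gives an exact criterion.

**Methods.** Theorem A rests on an inequality obtained at the maximum of a holomorphic section. The underlying observation is familiar for compact groups from Guillemin and Sternberg [GS]. Theorem B uses limits of subgroups, as in [J], but now the subgroups carry Gaussian states. Its proof ends with the argument of Kempf–Ness [KN] and King [Ki]. Theorem C removes the factor $m$ by polynomial interpolation. Polynomial eigenvalues and their leading terms also appear in Benson and Ratcliff's treatment of the Heisenberg case.

We write $\prec$ for weak containment. Inner products are linear in the first variable. Groups of the form $K\ltimes N$ are unimodular, amenable and of polynomial growth.

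## 2. The orbit map

We recall the parametrization of $\widehat G$ in recursive form. A *step* is a pair $(A,\chi)$, with $A\subset N$ a connected abelian normal subgroup of $G$ and $\chi\in\mathfrak a^*$, of one of two types.

**(I)** $A$ is the centre $Z$ of $N$, and $\chi$ is arbitrary.

**(II)** Here $Z$ is one-dimensional and central in $G$, and $N$ has class at least 3. We let $\mathfrak a$ be the penultimate nonzero term of the lower central series, so that $[\mathfrak n,\mathfrak a]=\mathfrak z$. We require $\chi|_{\mathfrak z}\ne0$. The orbit of $\chi$ is $\chi+\mathfrak z^\perp$. It contains a $K$-fixed point, unique up to $N^K$, and we take $\chi$ to be $K$-fixed.

In both cases the stabilizer of $\chi$ is $G_0=K_0\ltimes N_0$, where $K_0=K_\chi$ and $N_0$ is the centralizer of $A$ in $N$. The group $N_0$ is connected and normal in $G$. Put $I=\exp(\ker\chi)$ and $G_1=G_0/I$.

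By Mackey's theorem, $\pi_1\mapsto\operatorname{Ind}_{G_0}^G\pi_1$ is a bijection from the $\pi_1\in\widehat{G_1}$ in which $A$ acts by $e^{i\chi}$ onto the $\pi\in\widehat G$ lying over $G\chi$. On the geometric side,
$$A\cdot f=f+\mathfrak g_0^\perp\qquad\text{if } f|_{\mathfrak a}=\chi. \tag{2.1}$$
Hence $\mathcal O_1\mapsto G\cdot\{f:f|_{\mathfrak g_0}\in\mathcal O_1\}$ is a bijection between the corresponding sets of orbits.

Starting from a representation or an orbit, perform steps of type (I) until one of them leaves the group unchanged. Then perform a step of type (II) if possible, and repeat. After a number of steps bounded in terms of $\dim N$, we reach a *terminal group* $G_*=C\ltimes N_*$. We call $C\subset K$ the *little group*. The group $N_*$ is either trivial or a Heisenberg group, possibly one-dimensional, whose centre $Z$ is central in $G_*$ and carries a nontrivial character.

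Write $\mathfrak n_*=W\oplus\mathfrak z$, $C$-invariantly. An invariant compatible complex structure on $W$ gives the Fock representation $\mathcal F$ of $G_*$, in which $C$ fixes the vacuum $\Omega$. The terminal representations are $\sigma=\tau\otimes\mathcal F$ with $\tau\in\widehat C$.

Choose a unit highest weight vector $v$ for $\tau|_{C^0}$. Put $e=v\otimes\Omega$ and define $f_*\in\mathfrak g_*^*$ by $if_*(X)=\langle d\sigma(X)e,e\rangle$. Then $\lambda=f_*|_{\mathfrak c}$ is the highest weight. The orbit of $\sigma$ is $G_*f_*$, and $\mathcal O_\pi$ is obtained by retracing the steps.

Composing the steps gives a subgroup $D=C\ltimes M$ of $G$, with $M$ connected, and a surjection $D\to G_*$. We pull $\sigma$ and $f_*$ back to $D$. Then
$$\pi=\operatorname{Ind}_D^G\sigma,\qquad \{f\in\mathfrak g^*:f|_{\mathfrak d}=f_*\}\subset\mathcal O_\pi. \tag{2.2}$$
The algebra $\mathfrak p=\{X\in\mathfrak d_{\mathbb C}:d\sigma(X)e\in\mathbb Ce\}$ satisfies
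$$\mathfrak p+\bar{\mathfrak p}=\mathfrak d_{\mathbb C},\qquad d\sigma(X)e=if_*(X)e\quad(X\in\mathfrak p). \tag{2.3}$$
This is holomorphic induction from an invariant positive polarization, so it is the parametrization of [Li].

The representation $\pi$ is induced from the cocompact subgroup $CN$, by a representation whose restriction to $N$ is a finite multiple of an irreducible one. Consequently $\pi(a)$ is compact for $a\in L^1(G)$.

**Definition of $\pi_m$.** There are finitely many little groups up to conjugacy (Lemma 4). Let $m_0$ be the least common multiple of the numbers $|C/C^0|$.

Let $\mathcal O$ be admissible, and let $R=C_\lambda$ be the stabilizer of $\lambda$. Then $R\cap C^0=R^0$, and $e^{i\lambda}$ is a character of $R^0$. Its transfer to $R$ is a character with differential $i[R:R^0]\lambda$. For $m_0\mid m$, let $\vartheta_m$ be the power of this transfer with exponent $m/[R:R^0]$.

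By Borel–Weil, the irreducible $C^0$-module of highest weight $m\lambda$ extends to $RC^0$, with $R$ acting on the highest weight vector by $\vartheta_m$. Induction to $C$ gives an irreducible representation $\tau_m$. Let $\mathcal F_m$ be the Fock representation with central parameter multiplied by $m$. Put
$$\sigma_m=\tau_m\otimes\mathcal F_m,\qquad \pi_m(\mathcal O)=\operatorname{Ind}_D^G\sigma_m .$$
This representation is irreducible and has orbit $m\mathcal O$.

## 3. Proof of Theorem A

### 3.1. A maximum principle

Realize $\pi$ on functions with $\xi(gd)=\sigma(d)^{-1}\xi(g)$, where $G$ acts by left translation. Smooth vectors are smooth functions with values in smooth vectors [Po]. For a smooth vector $\xi$ put
$$\phi_\xi(g)=\langle\xi(g),e\rangle,\qquad |\xi|_\infty=\sup_G|\phi_\xi| .$$
Clearly $|\pi(a)\xi|_\infty\le\|a\|_1|\xi|_\infty$ for $a\in C_c^\infty(G)$.

**Lemma 1.** *If $\xi\ne0$ is smooth, then $|\phi_\xi|$ attains a positive maximum. For each maximum point $g$ there is $f\in\mathcal O_\pi$ with*
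$$\phi_{d\pi(X)\xi}(g)=if(X)\,\phi_\xi(g)\qquad(X\in\mathfrak g).$$

*Proof.* Since $e$ is cyclic, $\phi_\xi\ne0$. Smooth vectors of irreducible representations of $N$ are Schwartz functions [CG, §4.1]. As $K$ is compact, it follows that $\|\xi(g)\|\to0$ at infinity in $G/D$. Also, matrix coefficients of $\sigma$ vanish at infinity in $G_*/Z$. So the maximum is attained.

After translating $\xi$ we may assume $g=1$. The logarithmic derivative of $\phi_\xi$ at $1$ is purely imaginary, so the formula defines a real functional $f$. For $X\in\mathfrak p$,
$$if(\bar X)\phi_\xi(1)=\langle d\sigma(\bar X)\xi(1),e\rangle=-\langle\xi(1),d\sigma(X)e\rangle=if_*(\bar X)\phi_\xi(1).$$
Both $f$ and $f_*$ are real, so (2.3) gives $f|_{\mathfrak d}=f_*$. Now apply (2.2). ∎

Let $\mathcal P(\mathfrak g)=\mathfrak g_{\mathbb C}\oplus\mathbb C$, viewed as distributions supported at $1\in G$. For $P=X+c$, put $P(f)=if(X)+c$.

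**Definition.** An invariant set $L\subset\mathfrak g^*$ *controls* $\pi$, with constant $\kappa$, if for every $a\in C_c^\infty(G)$ with $\pi(a)\ne0$ there is $f\in L$ such that
$$|P(f)|\le\kappa\,\frac{\|a\|_1\,\|P*a\|_1}{\|\pi(a)\|^2}\qquad\text{for all }P\in\mathcal P(\mathfrak g). \tag{3.1}$$

Taking $P\in\mathfrak g$ shows that (3.1) bounds $f$. This will allow us to pass to limits.

**Lemma 2.** *If $\pi$ lies in the closure of $\mathcal S\subset\widehat G$, then the closure $L$ of $\bigcup_{\rho\in\mathcal S}\mathcal O_\rho$ controls $\pi$.*

*Proof.* We first show that $\mathcal O_\rho$ controls $\rho$ with constant 1. Let $\eta$ be an eigenvector of $\rho(a^**a)$ with eigenvalue $\|\rho(a)\|^2$. It is smooth. Put $\xi=\rho(a)\eta$. Then
$$\|\rho(a)\|^2|\eta|_\infty=|\rho(a^*)\xi|_\infty\le\|a\|_1|\xi|_\infty .$$
The functional $f$ given by Lemma 1 for $\xi$ satisfies
$$|P(f)|\,|\xi|_\infty\le|\rho(P*a)\eta|_\infty\le\|P*a\|_1|\eta|_\infty .$$
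These two inequalities give (3.1).

Now $\|\pi(a)\|\le\sup_{\rho\in\mathcal S}\|\rho(a)\|$. Choose $\rho_k\in\mathcal S$ approaching the supremum. The corresponding functionals are bounded, and any limit point satisfies (3.1) for $\pi$. ∎

Theorem A follows from Lemma 2 and the next proposition.

### 3.2. Control detects the orbit

**Proposition 3.** *If a closed invariant set $L$ controls $\pi$, then $\mathcal O_\pi\subset L$.*

*Proof.* We use induction on the number of steps.

*The terminal case.* Let $b(g)=\langle e,\pi(g)e\rangle$. By (2.3), $(X-if_*(X))*b=0$ for $X\in\mathfrak p$. If $N$ is trivial, then (3.1) with $a=b$ gives $f_*\in L$.

Otherwise write $g=\exp(w+z)k$ with $w\in W$ and $z\in\mathfrak z$. Put $a_r(g)=\beta(z/r)b(g)$, where $\beta\ge0$ is a bump function. The function $b$ and its derivatives have Gaussian decay in $w$. As $r\to\infty$ we have:

* $\|a_r\|_1=O(r)$, and $\|X*a_r\|_1=O(r)$ for $X\in\mathfrak g$;
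* $\|(X-if_*(X))*a_r\|_1=O(1)$ for $X\in\mathfrak p$;
* $\langle\pi(a_r)e,e\rangle=\int\beta(z/r)|b|^2$ is a positive constant times $r$.

Cutting off in $w$ and passing to a limit shows that (3.1) applies to $a_r$. It yields $f_r\in L$ with $f_r\to f_*$ on $\mathfrak p$, hence on $\mathfrak g$. So $f_*\in L$.

*The inductive step.* Let $(A,\chi)$ be the first step, and write $\pi=\operatorname{Ind}_{G_0}^G\pi_1$. Put
$$L_1=\{f|_{\mathfrak g_0}:f\in L,\ f|_{\mathfrak a}=\chi\}\subset\mathfrak g_1^*.$$
This set is invariant, and it is closed by (2.1). It suffices to show that $L_1$ controls $\pi_1$.

Choose a $K_0$-invariant complement $\mathfrak q$ to $\mathfrak g_0$ in $\mathfrak g$, and a $K_0$-invariant inner product on $\mathfrak a$. Define the equivariant injection $j:\mathfrak q\to\mathfrak a$ by $\langle jX,y\rangle=\chi([X,y])$. Give $\mathfrak q$ the inner product that makes $j$ isometric. On $\mathfrak q\times\mathfrak a$ put
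$$\gamma_0(x,y)=\exp\big(-\tfrac14|x|^2-\tfrac14|y|^2+\tfrac i2\langle jx,y\rangle\big),\qquad \nabla_X=-\partial_X+i\langle jX,y\rangle+i\partial_{jX}.$$
Then $\nabla_X\gamma_0=0$ for all $X\in\mathfrak q$.

Let $\delta>0$ be small. Multiply $\gamma_0$ by a wide radial cutoff to obtain a $K_0$-invariant $\gamma\in C_c^\infty(\mathfrak q\times\mathfrak a)$. We choose the cutoff so that $\gamma-\gamma_0$, its gradient, and $\nabla_X\gamma$ for $|X|\le1$ all have $L^1$-norm at most $\delta$.

Fix $b\in C_c^\infty(G_0)$ with $\pi_1(b)\neq0$, and regard it as a measure on $G$. Write $[g]$ for the point mass at $g$, and put
$$u_t(y)=e^{-i\chi(y)/t}[\exp(y/t)],\qquad a_t=\iint\gamma(x,y)\;u_t(y)*[\exp tx]*b\;dx\,dy .$$
For small $t>0$ we have $a_t\in C_c^\infty(G)$. We claim the following estimates as $t\to0$. The constant $c$ is independent of $b,\delta,t,P$, while the $O(t)$ terms may depend on $b,\delta,P$.

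**(a)** $\|a_t\|_1\le c\|b\|_1$, and $\|P*a_t\|_1\le c\|P*b\|_1+O(t)$ for $P\in\mathcal P(\mathfrak g_0)$.

**(b)** $\|(Y-i\chi(Y))*a_t\|_1\le ct\|b\|_1$ for $Y\in\mathfrak a$ with $|Y|\le1$.

**(c)** $\|P_{X,t}*a_t\|_1\le\delta\|b\|_1+O(t)$ for $X\in\mathfrak q$ with $|X|\le1$, where $P_{X,t}=tX-it^{-1}(jX-i\chi(jX))$.

**(d)** $\liminf\|\pi(a_t)\|\ge c^{-1}\|\pi_1(b)\|$.

For (a), note that $\mathfrak k_0$ commutes with the measure $\iint\gamma\,u_t(y)*[\exp tx]$, by invariance of $\gamma$. An element $X\in\mathfrak n_0$ commutes with $u_t(y)$. Moreover, $\operatorname{Ad}(\exp(-tx))X-X$ lies in $\mathfrak n_0$ and is $O(t)$.

For (b), use $(Y-i\chi(Y))*u_t(y)=t\,\partial_Yu_t(y)$ and integrate by parts.

For (c), we also use
$$tX*u_t(y)=u_t(y)*(tX+[X,y])=u_t(y)*tX+i\langle jX,y\rangle u_t(y)+t\,\partial_{[X,y]}u_t(y).$$
In the local coordinates $\exp(\mathfrak q)G_0$ we have
$$tX*[\exp tx]=\partial_{V(tx)}[\exp tx]+t\,[\exp tx]*V'(tx).$$
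Here $V$ and $V'$ are smooth, with values in $\mathfrak q$ and $\mathfrak g_0$ respectively, $V(0)=X$, and $\partial$ acts on the variable $x$. Integration by parts shows that, up to $O(t)$ in $L^1$, the function $P_{X,t}*a_t$ is obtained from $a_t$ by replacing $\gamma$ with $\nabla_X\gamma$. This proves (c).

For (d), let $h\in C_c(\mathfrak q)$ and let $\eta$ be a vector of $\pi_1$. Define a vector of $\pi$, supported near the coset $G_0$, by
$$J_t(h\otimes\eta)(\exp ts)=t^{-\dim\mathfrak q/2}h(s)\eta\qquad(s\in\mathfrak q).$$
With suitably normalized measures, its norm tends to $\|h\|_2\|\eta\|$. Up to errors tending to zero in norm, the group acts on these vectors as follows:

* $\pi(u_t(y))$ multiplies $h(s)$ by $e^{-i\langle js,y\rangle}$;
* $\pi(\exp tx)$ replaces $h(s)$ by $h(s-x)$;
* for $k_0n_0\in G_0$, the operator $\pi(k_0n_0)$ replaces $h(s)\eta$ by $h(k_0^{-1}s)\,\pi_1(k_0n_0)\eta$.

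The last statement uses the normality of $N_0$. Fix a nonzero radial $h\ge0$. By dominated convergence,
$$\|\pi(a_t)J_t(h\otimes\eta)\|\to\|T_\gamma h\|_2\,\|\pi_1(b)\eta\|,\qquad T_\gamma h(s)=\iint\gamma(x,y)e^{-i\langle js,y\rangle}h(s-x)\,dx\,dy .$$
For $\gamma_0$, the $y$-integral is a positive multiple of $e^{-|x|^2/4-|s-x/2|^2}$, so $T_{\gamma_0}h\ne0$. Since $\|T_\gamma-T_{\gamma_0}\|\le\delta$, (d) follows.

Now apply (3.1) to $a_t$, obtaining $f_t\in L$. By (a) and (d),
$$\limsup_{t\to0}|P(f_t)|\le\kappa c^4\,\frac{\|b\|_1\|P*b\|_1}{\|\pi_1(b)\|^2}\qquad(P\in\mathcal P(\mathfrak g_0)). \tag{3.2}$$
The imaginary part of $P_{X,t}(f_t)$ is $tf_t(X)$. So, for small $t$, (b) and (c) give
$$\big|f_t|_{\mathfrak a}-\chi\big|\le c't,\qquad \big|f_t|_{\mathfrak q}\big|\le c'\delta/t ,$$
where $c'$ is independent of $\delta$ and $t$.

For $Y\in\mathfrak a$, the functional $f_t+f_t([\,\cdot\,,Y])$ is $A$-conjugate to $f_t$. The pairing $f_t([X,jX'])$ on $\mathfrak q$ tends to the inner product. So we can choose $Y\in j\mathfrak q$ with $|Y|\le2c'\delta/t$ such that this conjugate vanishes on $\mathfrak q$. Since $\chi([\mathfrak g_0,\mathfrak a])=0$, its restriction to $\mathfrak g_0$ differs from that of $f_t$ by $(f_t-\chi)([\,\cdot\,,Y])=O(\delta)$. Its restriction to $\mathfrak a$ is unchanged.

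Let $t\to0$ and then $\delta\to0$ along subsequences. We obtain a point of $L_1$ satisfying the bound in (3.2).

It remains to pass from $G_0$ to $G_1=G_0/I$. Given $b_1\in C_c^\infty(G_1)$ with $\pi_1(b_1)\ne0$, choose $b\in C_c^\infty(G_0)$ whose integral along $I$ is $b_1$. Let $\mu_r$ be the uniform probability measure on the ball of radius $r$ in the vector group $I$. Then $\pi_1(b*\mu_r)=\pi_1(b_1)$, and $\|P*b*\mu_r\|_1\to\|P*b_1\|_1$ for every $P$. Apply the bound just proved to $b*\mu_r$ and let $r\to\infty$. This shows that $L_1$ controls $\pi_1$. ∎

## 4. Proof of Theorem B

By Theorem A, it suffices to prove that $\pi_m$ is continuous. We encode $\pi_m(\mathcal O)$ by a positive definite measure, in a class that is stable under limits and under the steps of §2.

### 4.1. Tame subgroups

Let $\mathsf M_d=\mathbb C^d\rtimes U(d)$. Then $G\times\mathsf M_d$ is the semidirect product of $K\times U(d)$ and $\mathsf N=N\times\mathbb C^d$. A bar over an element or subgroup denotes its projection to $K\times U(d)$.

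Fix a faithful unitary representation of $K$ containing $\mathfrak n_{\mathbb C}$, and use the resulting operator norm on $\mathfrak k\oplus\mathfrak u(d)$. We keep this norm for all groups obtained from $G$ by steps.

The exponential map is a homeomorphism from $\{X:\|\bar X\|<1\}$ onto the open set of elements lying over $\exp\{\|\bar X\|<1\}$. This follows by induction along the central series, since $(e^z-1)/z\ne0$ for $|z|<2\pi$. The same statement holds inside any closed subgroup $E$ with $\bar E$ compact and $E\cap\mathsf N$ connected.

Let $0<\varepsilon\le1$. Call a closed subgroup $E$ *$\varepsilon$-tame* if
$$\|\bar X\|<\varepsilon\ \text{ and }\ \exp X\in E\quad\Longrightarrow\quad X\in\mathfrak e .$$
This property is invariant under conjugation. Every closed subgroup of $K\times U(d)$ is $\varepsilon$-tame for some $\varepsilon$.

**Lemma 4.** *Fix $\varepsilon$.*

1. *$E$ is tame if and only if $E\cap\mathsf N$ is connected and $\bar E$ is closed and tame. In that case $E\cong\bar E\ltimes(E\cap\mathsf N)$.*
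2. *Suppose tame groups $E_k$ converge to $E$ in the Chabauty topology, and the $\mathfrak e_k$ converge. Then $E$ is tame and $\mathfrak e=\lim\mathfrak e_k$.*
3. *Each closed subgroup of $K\times U(d)$ has finitely many conjugacy classes of tame subgroups. Little groups are tame in $K$.*

*Proof.* (1) Let $E$ be tame. Taking $\bar X=0$ shows that $E\cap\mathsf N$ is connected. If $\|\bar X\|<\varepsilon$ and $\exp\bar X\in\bar E$, then the logarithm of a lift in $E$ lies in $\mathfrak e$, so $\bar X\in\bar{\mathfrak e}$. Thus $\bar E$ is locally closed, hence closed, and it is tame. The converse follows by comparing the logarithm in $E$ with the ambient one. Extensions of compact groups by simply connected nilpotent groups split.

(2) Clearly $\exp(\lim\mathfrak e_k)\subset E$. If $\exp X\in E$ and $\|\bar X\|<\varepsilon$, there are $X_k\to X$ with $\exp X_k\in E_k$. Hence $X\in\lim\mathfrak e_k$.

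(3) Otherwise take pairwise nonconjugate tame subgroups $S_k$ converging to $S$ as in (2). By [MZ], all subgroups contained in a small enough neighbourhood of $S$ are conjugate into $S$. Since $\dim S_k=\dim S$, the $S_k$ are eventually conjugate to open subgroups of $S$. There are only finitely many of these, a contradiction.

A little group is obtained by successively taking stabilizers of vectors in subquotients of $\mathfrak n^*$. If $\|X\|<1$ and $\exp X$ fixes such a vector, then $X$ annihilates it. ∎

### 4.2. Gaussian data

On the Fock space of $\mathbb C^d$, let $\Gamma$ be the natural action of $U(d)$. Let $\mathsf W(w)$ be the Weyl operators, normalized by
$$\mathsf W(w)\mathsf W(w')=e^{i\operatorname{Im}\langle w,w'\rangle}\mathsf W(w+w'),\qquad\langle\mathsf W(w)\Omega,\Omega\rangle=e^{-|w|^2/2}.$$
A *Gaussian* on a Lie group is the vacuum coefficient $\Psi=\zeta e^{-|w|^2/2}$ of a unitary representation of the form
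$$U(h)=\zeta(h)\,\mathsf W(w(h))\,\Gamma(u(h)),\qquad|\zeta|=1 .$$
The homomorphism $(w,u)$ into $\mathsf M_d$ is its *motion*, and is regarded as part of the structure. We call $w$ the translation part and $u$ the linear part.

Products and complex conjugates of Gaussians are Gaussians. Let $d\Psi$ denote the differential at $1$, and write $w_s=w(\exp sX)$. The group law gives
$$\zeta(\exp X)=\exp\Big(d\Psi(X)+i\int_0^1\operatorname{Im}\langle w_s,\dot w_s\rangle\,ds\Big). \tag{4.1}$$
The motion of a compact group has a fixed point $-v$. So the Gaussians on a compact group are exactly the functions
$$\alpha(s)\,e^{\langle u(s)v-v,\,v\rangle},\qquad\alpha\text{ a character}. \tag{4.2}$$

A *datum at $f\in\mathfrak g^*$* is an $\varepsilon$-tame subgroup $E\subset G\times\mathsf M_d$, together with a Gaussian $\Psi$ on $E$ whose motion is the second projection and which satisfies $d\Psi=if\circ\mathrm{pr}_1$. Data can be conjugated by $G$. For $n\ge1$ define
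$$\Theta^n(a)=\int_Ea(\mathrm{pr}_1h)\,\Psi(h)^n\,dh\qquad(a\in C_c(G)).$$

To see that this converges, fix a compact identity neighbourhood $V$ in $G\times\mathsf M_d$. Fix also a compactly supported continuous $\beta\ge0$ with $\beta\ge1$ on $V^{-1}V$, and normalize $dh$ by $\int_E\beta=1$. Every left translate of $V$ then has measure at most 1. A covering argument gives, for compact $Q\subset G$,
$$\operatorname{vol}\{h\in E:\ \mathrm{pr}_1h\in gQ,\ |w(h)|\le r\}\le c_Q(1+r)^{2d}, \tag{4.3}$$
uniformly in $g\in G$ and in $E$. Hence $\Theta^n$ is a Radon measure of polynomial growth.

For a positive definite measure $\Theta$, let $[\Theta]$ be the representation defined by the inner product $\Theta(b^**a)$ on $C_c(G)$. We use two standard facts.

* If $\Theta_k\to\Theta$ vaguely, then $[\Theta]\prec\{[\Theta_k]\}$.
* A positive definite measure on a closed unimodular subgroup is positive definite on the whole group, and defines there the induced representation [Bl].

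By the second fact, $\Psi^n\,dh$ is positive definite on $G\times\mathsf M_d$. Since $\mathsf M_d$ is amenable, the constant 1 is a bounded, locally uniform limit of functions $c^**c$ with $c\in C_c(\mathsf M_d)$. Dominated convergence then shows that $\Theta^n$ is positive definite.

**Lemma 5.** *Let $(E_k,\Psi_k)$ be data at $f_k$, with $d$ and $\varepsilon$ fixed, and let $f_k\to f$. There are a subsequence and a datum $(E,\Psi)$ at $f$ such that $E_k\to E$ and $[\Theta^n]\prec\{[\Theta_k^n]\}$ for all $n$.*

*Proof.* Pass to a subsequence as in Lemma 4(2). Tameness and (4.1) show that the $\Psi_k$ are equicontinuous at $1$. Being positive definite, they are uniformly equicontinuous. By Arzelà–Ascoli we may assume that there is a continuous $\Psi$ on $E$ with $\Psi_k(h_k)\to\Psi(h)$ whenever $h_k\to h$. The group law and (4.1) pass to the limit, so $(E,\Psi)$ is a datum at $f$.

Every vague limit point of the normalized Haar measures is supported in $E$, left $E$-invariant and normalized. So these measures converge to the Haar measure of $E$. Estimate (4.3) controls the tails uniformly, and therefore $\Theta_k^n\to\Theta^n$ vaguely. ∎

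### 4.3. The data of admissible orbits

Let $G_*$ and $f_*$ come from an admissible orbit. Let $\Phi_m$ be the diagonal matrix coefficient of $\sigma_m$ at the unit vector (highest weight vector)$\,\otimes\,\Omega$.

**Lemma 6.** *There is a Gaussian $\hat\Phi$ on some $G_*\times\mathbb T^r$ such that*
$$d\hat\Phi=im_0f_*\oplus0,\qquad \int_{\mathbb T^r}\hat\Phi(g,z)^n\,dz=c_n\Phi_{nm_0}(g)\quad\text{with }c_n>0 .$$
*Its translation part is injective on $N_*/Z$. Its linear part $\hat u$ is trivial on $N_*$ and faithful on $\mathbb T^r$. For a given $C$, only finitely many $(r,\hat u)$ occur, up to equivalence.*

*Proof.* The vacuum coefficient of $\mathcal F_{m_0}$ is a Gaussian, and its $n$-th power is the vacuum coefficient of $\mathcal F_{nm_0}$. Its linear part is a $C$-submodule of $\mathfrak n_{\mathbb C}$. It remains to treat $\tau_{m_0}$.

Place $\lambda$ in a fixed Weyl chamber. Then only finitely many groups $R$ occur. For a character $\vartheta$ of $R$ with dominant restriction to $R^0$, let $\varphi_\vartheta$ be the highest weight coefficient of the corresponding representation of $RC^0$, extended by zero to $C$. It is a coefficient of the induced representation of $C$. Cartan multiplication gives $\varphi_{\vartheta\vartheta'}=\varphi_\vartheta\varphi_{\vartheta'}$.

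By Gordan's lemma, these characters form a finitely generated monoid. Hence
$$\varphi_{\vartheta_{m_0}}(s)=\prod_{l=1}^r\langle\rho_l(s)v_l,v_l\rangle^{n_l}\qquad(s\in C),$$
where the representations $\rho_l$ and unit vectors $v_l$ depend only on $(C,R)$. By (4.2), the function
$$\prod_l z_l^{-n_l}\exp\big(n_l(z_l\langle\rho_l(s)v_l,v_l\rangle-1)\big)$$
is a Gaussian on $C\times\mathbb T^r$. Its linear part is $\bigoplus z_l\rho_l(s)$ and its differential is $im_0\lambda\oplus0$. Expanding the exponentials shows that its $n$-th power integrates over $\mathbb T^r$ to a positive multiple of $\varphi_{\vartheta_{nm_0}}$. Multiply it by the vacuum coefficient of $\mathcal F_{m_0}$ to obtain $\hat\Phi$. ∎

Embed $D\times\mathbb T^r$ in $G\times\mathsf M_d$, using the inclusion of $D$ and the motion of $\hat\Phi$. By Lemmas 4 and 6, the image is $\varepsilon$-tame for an $\varepsilon$ depending only on $G$. **We fix this $\varepsilon$.** After adding trivial summands, we may also take $d=d_0$, depending only on $G$.

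The associated measure $\Theta^n$ is a positive multiple of $\Phi_{nm_0}$ times Haar measure on $D$. By conjugation we obtain:

$$\text{for } f\in\mathcal O\subset\mathfrak g^\ddagger\text{ there is a datum at }m_0f\text{ with }d=d_0\text{ and }[\Theta^n]=\pi_{nm_0}(\mathcal O)\text{ for all }n. \tag{4.4}$$

### 4.4. Performing a step

**Lemma 7.** *Let $(E,\Psi)$ be a datum at $f$, and let $(A,\chi)$ be a step with $\chi=f|_{\mathfrak a}$. In type (II), assume $Z\times1\subset E$. Then $G_1$ has a datum $(E_1,\Psi_1)$ at $f|_{\mathfrak g_0}$, with $d$ increased by at most $\dim N$, such that $(A/I)\times1\subset E_1$ and*
$$\operatorname{Ind}_{G_0}^G[\Theta_1^n]\prec[\Theta^n]\qquad\text{for all }n .$$

*Proof.* Put $B=1$ in type (I) and $B=Z$ in type (II). Choose a $K$-invariant inner product on $\mathfrak a$. Then $G$ acts by affine isometries on $\Sigma=\chi+\mathfrak b^\perp\subset\mathfrak a^*$, and the linear part of this action is trivial on $N$.

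Let $A\rtimes G$ act on $L^2(\Sigma)$ by $((y,g)F)(\xi)=e^{i\xi(y)}F(g^{-1}\xi)$. For $t>0$, the normalized coefficient of the function $e^{-t|\xi-\chi|^2}$ is
$$\Lambda_t(y,g)=\exp\Big(\tfrac i2(\chi+g\chi)(y)-\tfrac t2|g\chi-\chi|^2-\tfrac1{8t}|y'|^2\Big),$$
where $y'$ is the image of $y$ in $\mathfrak a/\mathfrak b\cong\mathfrak b^\perp$. By the Bargmann transform, $\Lambda_t$ is a Gaussian. Its linear part is the action on $(\mathfrak b^\perp)_{\mathbb C}$, and its translation part is
$$\sqrt t\,(g\chi-\chi)+\frac{i\,y'}{2\sqrt t}. \tag{4.5}$$

On $A\rtimes E$ consider the Gaussian $\Lambda_t(y,g)\Psi(h)$, where $g=\mathrm{pr}_1h$. Map $A\rtimes E$ to $G\times\mathsf M_{d+\dim\Sigma}$, using $(y,h)\mapsto\exp(y)g$ and the motion of this Gaussian. By (4.5), the kernel is the antidiagonal copy of $B$, on which the Gaussian equals 1.

The image $E_t$ is $\varepsilon$-tame by Lemma 4(1). Indeed, its nilpotent part is connected, and $\bar E_t$ is the graph of a representation of $\bar E$ whose differential does not increase norms. Since $d\Lambda_t(Y,X)=i\chi(Y)$, we obtain a datum $(E_t,\Psi_t)$ at $f$.

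We claim that $[\Theta_t^n]\prec[\Theta^n]$. Choose a Schwartz density $\mu$ on $A$ with
$$\int e^{-in\xi(y)}\,d\mu(y)=e^{-nt|\xi-\chi|^2}\qquad(\xi\in\Sigma).$$
Let $g\mu$ be its image under conjugation by $g$. By Fourier inversion, the convolution of $\mu^**(g\mu)$ with the measure $e^{in\chi}\,db$ on $B$ has density proportional to
$$\int_\Sigma e^{in\xi(y)}e^{-nt|\xi-\chi|^2-nt|\xi-g\chi|^2}\,d\xi=\text{const}\cdot\Lambda_t(y,g)^n .$$
Also $\Psi(bh)=e^{i\chi(\log b)}\Psi(h)$ for $b\in B$. Therefore $\Theta_t^n$ is a positive multiple of $\mu^**\Theta^n*\mu$. These integrals converge absolutely, by polynomial growth. If $\mu$ had compact support, this convolution would define a subrepresentation of $[\Theta^n]$. Truncating $\mu$ and passing to the vague limit proves the claim.

Now let $t\to\infty$ and apply Lemma 5, obtaining a datum $(E',\Psi')$ at $f$. Formula (4.5) shows that
$$A\times1\subset E'\subset G_0\times\mathsf M_{d+\dim\Sigma}.$$
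On $A\times1$ the function $\Psi'$ is the character $e^{i\chi}$. So the datum descends to a datum $(E'/I,\Psi')$ for $G_1$. By [Bl], the measure of $(E',\Psi')$ defines the representation $\operatorname{Ind}_{G_0}^G[\Theta_1^n]$ of $G$. ∎

### 4.5. Nonvanishing

**Lemma 8.** *Let $u:S\to U(d)$ be a representation of a compact Lie group. There is a positive integer $n(S,u)$ with the following property.*

*Let $F=S\ltimes Q$, with $Q$ connected, simply connected and nilpotent. Let $\Psi$ be a Gaussian on $F$ with $d\Psi=0$. Suppose that its linear part is $u$, extended trivially to $Q$, and that its translation part is injective on $Q$. Then $\int_F\Psi^n>0$ for all positive multiples $n$ of $n(S,u)$.*

*Proof.* We first reduce to $S$. By (4.1), $Q$ acts by the operators $\mathsf W(x)$, without phases, where $x$ runs over an $S$-stable real subspace $T\subset\mathbb C^d$. The group law forces $\operatorname{Im}\langle T,T\rangle=0$.

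Write $\Psi|_S$ as in (4.2), so that $w(s)=sv-v$. Decompose $v=v_1+iv_2+v'$, with $v_1,v_2\in T$ and $v'\perp T+iT$. Conjugation by $U(s)$ takes $\mathsf W(x)$ to $\mathsf W(sx)$ with no phase, so $\operatorname{Im}\langle sv-v,T\rangle=0$. Thus $v_2$ is $S$-fixed and may be discarded. Then
$$\Psi(xs)=e^{-|x+sv_1-v_1|^2/2}\,\alpha(s)\,e^{\langle sv'-v',v'\rangle}\qquad(x\in T\cong Q).$$
Integrating over $x$, we find that $\int_F\Psi^n$ is a positive multiple of
$$\int_S\alpha(s)^ne^{n\langle sv',v'\rangle}\,ds=\sum_{l\ge0}\frac{n^l}{l!}\,\|\Pi_l\,v'^{\otimes l}\|^2,\qquad \Pi_l=\int_S\alpha(s)^nu(s)^{\otimes l}\,ds .$$
Say that a polynomial $p$ on $\mathbb C^d$ has *weight* $\omega$ if $p(sx)=\omega(s)p(x)$. The sum is positive if some polynomial of weight $\alpha^{-n}$ is nonzero at $v'$.

The condition $d\Psi=0$ says that $d\alpha(X)+\langle Xv',v'\rangle=0$ for $X\in\mathfrak s$. On $S_{\mathbb C}=S\exp(i\mathfrak s)$ consider the function
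$$g\mapsto|gv'|^2+2\log|\alpha(g)| .$$
It is left $S$-invariant, convex along each curve $\exp(itX)$, and critical at $1$. So it is minimal at $1$, and hence nonnegative.

The orbit $\{(gv',\alpha(g))\}\subset\mathbb C^d\times\mathbb C$ therefore lies in $\{(x,z):|z|^2e^{|x|^2}\ge1\}$. Its closure misses $\mathbb C^d\times0$. So some invariant polynomial vanishes on $\mathbb C^d\times0$ but not at $(v',1)$. Expanding it in $z$ gives a polynomial of weight $\alpha^{-k}$, for some $k\ge1$, that is nonzero at $v'$.

It remains to make $k$ uniform. The ring of invariants of the closed commutator subgroup of $S$ is generated by finitely many polynomials $p_l$ with weights $\omega_l$. Some monomial in the $p_l$ has weight $\alpha^{-k}$ and is nonzero at $v'$. So $\alpha^{-1}$ lies in the saturation of the monoid generated by $\{\omega_l:p_l(v')\ne0\}$, inside the finitely generated group $\operatorname{Hom}(S,\mathbb T)$.

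By Gordan's lemma this saturation is finitely generated. Hence one exponent carries all of it into the monoid. Let $n(S,u)$ be a common multiple of these exponents over all subsets of the $\omega_l$. ∎

### 4.6. End of the proof

Let $\mathcal O_k\to\mathcal O$ in $\mathfrak g^\ddagger/G$. The quotient map is open, so there are $f_k\in\mathcal O_k$ converging to some $f\in\mathcal O$.

Apply Lemma 5 to the data (4.4) at $m_0f_k$. Then apply Lemma 7 along the steps for $m_0f$, conjugating where the reduction requires it. Each step of type (II), and the end of the reduction, is preceded by a step of type (I) that leaves the group unchanged. That step puts $Z\times1$ into the group of the datum.

We obtain an $\varepsilon$-tame datum $(E,\Psi)$ for $G_*$ at $m_0f_*$. It has $Z\times1\subset E$, its $d$ is bounded in terms of $G$, and
$$\operatorname{Ind}_D^G[\Theta^n]\prec\{\pi_{nm_0}(\mathcal O_k):k\ge1\}\qquad\text{for all }n. \tag{4.6}$$
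Here we have used that induction preserves weak containment.

The product $\Psi\,\overline{\hat\Phi}$ is a Gaussian on $(E/Z)\times\mathbb T^r$. It satisfies the hypotheses of Lemma 8, with $S=\bar E\times\mathbb T^r$. By Lemmas 4(3) and 6, the pairs $(S,u)$ that can arise in this way form finitely many isomorphism classes, depending only on $G$. Define $m(G)$ to be $m_0$ times a common multiple of their integers $n(S,u)$.

Let $m=nm_0$ be a multiple of $m(G)$. Lemmas 6 and 8 give
$$\int_{G_*/Z}\overline{\Phi_m}\,d\Theta^n>0 .$$
Let $a$ be $\overline{\Phi_m}$ multiplied by a bump function of integral 1 in the central variable. If $Z$ is trivial, take $a=\overline{\Phi_m}$. This function decreases rapidly, so it defines a vector of $[\Theta^n]$. The representation $\sigma_m$ is square integrable modulo $Z$, and has the same $Z$-character as $[\Theta^n]$. Schur orthogonality gives
$$\Theta^n(a^**[g]*a)=c\,\Phi_m(g)\int_{G_*/Z}\overline{\Phi_m}\,d\Theta^n,\qquad c>0 .$$
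Thus $\sigma_m$ is a subrepresentation of $[\Theta^n]$. By (4.6), $\pi_m(\mathcal O)$ lies in the closure of $\{\pi_m(\mathcal O_k)\}$.

The orbit space is first countable, so $\pi_m$ maps closures into closures and is continuous. Its composition with the continuous orbit map is dilation by $m$, which is a homeomorphism of $\mathfrak g^*/G$. Hence $\pi_m$ is an embedding. ∎

## 5. Gelfand pairs

Let $H\subset K$ be a closed subgroup such that $G/H$ is connected and $(G,H)$ is a Gelfand pair. Let $\widehat G_H$ be the set of $\pi\in\widehat G$ with a nonzero $H$-fixed vector. Each $\mathsf D\in U(\mathfrak g)^H$ acts on that vector by a scalar $\hat{\mathsf D}(\pi)$.

Convergence in $\widehat G_H$ is locally uniform convergence of spherical functions. This is equivalent to convergence of all the eigenvalues $\hat{\mathsf D}$; see [FR]. Indeed, elliptic estimates make spherical functions with bounded Laplace eigenvalue precompact in $C^\infty(G/H)$, and a spherical function is determined by its eigenvalues.

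**Theorem 9.** *Suppose the orbit map is injective on $\widehat G_H$. There are points $f_\pi\in\mathcal O_\pi\cap\mathfrak h^\perp$ such that, for $\pi_k,\pi\in\widehat G_H$, the following are equivalent:*

1. *$\pi_k\to\pi$;*
2. *$\mathcal O_{\pi_k}\to\mathcal O_\pi$;*
3. *$Hf_{\pi_k}\to Hf_\pi$ in $\mathfrak h^\perp/H$.*

*Proof.* Let $\xi$ be the $H$-fixed vector of $\pi$, and put $\phi=\phi_\xi$. Let $g_0$ be a maximum point of $|\phi|$, and let $f_\pi$ be the functional given by Lemma 1. It vanishes on $\mathfrak h$.

*Powers of $\pi$.* Let $n\ge1$. The vector $e^{\otimes n}$ generates an irreducible representation of $C^0M$ inside $\sigma^{\otimes n}$. It is the tensor product of $\mathcal F_n$ with the $C^0$-module of highest weight $n\lambda$. The representation of $G$ induced from it is a finite sum of irreducible representations with orbit $n\mathcal O_\pi$.

Project $\xi(g)^{\otimes n}$ onto this $C^0M$-module. Since $\xi$ is bounded and square integrable, we obtain an $H$-fixed vector of the induced representation. Its pairing with $e^{\otimes n}$ is $\phi^n\neq0$. So there is $\pi^{[n]}\in\widehat G_H$ with orbit $n\mathcal O_\pi$. It is unique by hypothesis, and therefore
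$$\mathsf D\phi^n=\hat{\mathsf D}(\pi^{[n]})\,\phi^n ,$$
where $\mathsf D$ acts through left translation.

Evaluate this identity at $g_0$. If $\mathsf D$ has order $l$, the Leibniz rule shows that $\hat{\mathsf D}(\pi^{[n]})$ is a polynomial in $n$ of degree at most $l$. If $\mathsf D$ is the symmetrization of an $H$-invariant homogeneous polynomial $p$ of degree $l$ on $\mathfrak g^*$, then by Lemma 1 the coefficient of $n^l$ is $i^lp(f_\pi)$.

*If $m_0\mid n$, then $\pi^{[n]}=\pi_n(\mathcal O_\pi)$.* Let $r_j$ be coset representatives for $R/R^0$. The highest weight vectors of weight $\lambda$ in $\tau$, together with zero, form an $R$-stable space. On it the functional $v'\mapsto\langle v'\otimes\Omega,\xi(g_0)\rangle$ is nonzero. Choose $v'$ so that this functional is nonzero at every $\tau(r_j)v'$.

Let $e'$ be the symmetric product of the vectors $\tau(r_j)v'\otimes\Omega$, each repeated $n/[R:R^0]$ times. By the definition of the transfer, $R$ acts on $e'$ by $\vartheta_n$. So $e'$ generates a copy of $\sigma_n$. Moreover $\langle\xi(g_0)^{\otimes n},e'\rangle\ne0$. Projecting $\xi(g)^{\otimes n}$ onto this copy gives a nonzero $H$-fixed vector of $\pi_n(\mathcal O_\pi)$. The assertion follows from uniqueness.

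*The equivalences.* Theorem A gives (1)⇒(2), and (3)⇒(2) is clear.

Assume (2). By Theorem B, $\pi_k^{[n]}\to\pi^{[n]}$ for every multiple $n$ of $m(G)$. So the polynomials $n\mapsto\hat{\mathsf D}(\pi_k^{[n]})$ converge to $n\mapsto\hat{\mathsf D}(\pi^{[n]})$ at infinitely many points. Their degrees are bounded, so they converge coefficientwise.

Evaluating at $n=1$ gives (1). The leading coefficients give $p(f_{\pi_k})\to p(f_\pi)$ for every $H$-invariant polynomial $p$. Since $H$ is compact, this is (3). ∎

**Proof of Theorem C.** Take $H=K$. By [BR1], the orbit map is injective on $\widehat G_K=\Delta(K,N)$, and $\mathcal O_\pi\cap\mathfrak k^\perp$ is a single $K$-orbit. This orbit must be $Kf_\pi$. The conjecture is the equivalence of (1) and (3). ∎

**Corollary 10.** *Suppose that $K$ is connected, that the orbit map is injective, and that $\pi|_K$ is multiplicity free for every $\pi\in\widehat G$. Let $\nu$ be any $K$-type of $\pi$. Then $\pi_k\to\pi$ if and only if $\mathcal O_{\pi_k}\to\mathcal O_\pi$ and $\nu$ occurs in $\pi_k$ for all large $k$.*

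*Proof.* Containing $\nu$ is an open condition in $\widehat G$. Apply Theorem 9 to the Gelfand pair $(G\times K,\operatorname{diag}K)$ and the representations $\pi_k\boxtimes\nu^*$. ∎

For $U(n)\ltimes\mathbb H_n$, the list of convergent orbits in [EGL, Theorem 4.4], together with the branching and Pieri rules, shows that the condition on $\nu$ is automatic. This recovers the homeomorphism theorem of [EGL].
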